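\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\GL}{\mathrm{GL}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Subvarieties with bounded singularities]{On generating Chow groups by subvarieties with bounded singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $m$, and in every codimension greater than one, the Chow group of a large Grassmannian is not generated by subvarieties whose points all have multiplicity at most $m$. The obstruction is a polynomial in Steenrod operations, and works over any algebraically closed field. Over the complex numbers we also show that the local Betti numbers of generators must grow at least like the square root of the ambient dimension. In codimension two this order of growth is exact.
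\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$. The Chow group $\CH^c(X)$ is generated by the classes of subvarieties $Z\subset X$ of codimension $c$, with no restriction on their singularities. Borel and Haefliger \cite[\S5.17]{BH} asked whether smooth subvarieties would be enough, and Hartshorne, Rees and Thomas \cite{HRT} found that they are not. Two questions remain. Is there a bound on the singularities, depending only on $c$, such that the subvarieties obeying it always generate? If there is none, how quickly must the singularities worsen as the dimension of $X$ grows?

We measure a singularity in two ways. At a closed point $x$, let $e_x(Z)$ be the multiplicity of $Z$, and let
\[
b_x(Z)=\sum_i\dim_k \mathrm{Tor}_i^{\OO_{X,x}}(\OO_{Z,x},k)
\]
be its total Betti number. Both are zero when $x\notin Z$. We call $Z$ {\em $m$-bounded} if at every closed point at least one of these two numbers is at most $m$. For example, every local complete intersection is $2^c$-bounded. A finite list of singularities, taken up to products with smooth factors, is $m$-bounded for some $m$.

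Let $G_n$ be the Grassmannian of $n$-planes in $k^{2n}$, and let $h$ be its hyperplane class.

\begin{thm}\label{main}
Let $c\geq 2$ and $m\geq1$, and let $p>c$ be a prime different from the characteristic of $k$. If $n$ is sufficiently large, then the class of every $m$-bounded subvariety of codimension $c$ in $G_n$ is congruent modulo $p$ to a multiple of $h^c$. In particular, these classes do not generate $\CH^c(G_n)$.
\end{thm}

So the first question has a negative answer, even for homological equivalence. Multiplying the cycles by a fixed integer does not help.

\begin{cor}\label{stable}
Let $z$ be an integral polynomial in the tautological Chern classes, homogeneous of degree $c\geq2$. The following are equivalent.
\begin{enumerate}
\item There are $m,q\geq1$ such that, for infinitely many $n$, the class $qz\in\CH^c(G_n)$ is an integral combination of classes of $m$-bounded subvarieties.
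\item The polynomial $z$ is a multiple of $h^c$.
\end{enumerate}
In particular, no Schubert class of codimension at least two satisfies {\rm(1)}.
\end{cor}

Theorem \ref{main} comes from an obstruction which is valid on all smooth varieties. It involves Milnor's operations $D_r$, of degree $p^r-1$, whose definition is recalled in Section 2.

\begin{thm}\label{obstruction}
Let $c$, $m$ and $p$ be as in Theorem \ref{main}. There is a nonzero polynomial $Q\in\F_p[t_1,\ldots,t_M]$, homogeneous for the weights $\deg t_r=c-1+p^r$, such that
\[
Q\big(D_1[Z],\ldots,D_M[Z]\big)=0\quad\mbox{in }\CH^*(X)/p
\]
for every smooth quasi-projective variety $X$ and every $m$-bounded subvariety $Z\subset X$ of codimension $c$.
\end{thm}

For the second question we take $k=\C$. Let $B_c(N)$ be the least $b$ such that, for every smooth projective $X$ of dimension $N$, the group $\CH^c(X)$ is generated by subvarieties with $b_x(Z)\leq b$ at all points. We set $B_c(N)=\infty$ if there is no such $b$.

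\begin{thm}\label{growth}
For all $N\geq c\geq2$ we have $B_c(N)>\frac12\sqrt{N/c}-1$. In codimension two we also have $B_2(N)\leq 2\sqrt N+2$.
\end{thm}

These statements have no counterpart for divisors, where Bertini's theorem supplies smooth generators. In higher codimension the known results depend on the dimension $d$ of the cycles. In characteristic zero, smooth subvarieties generate when $d<c$. Hironaka \cite{Hir} proved this for $d\leq3$, and Koll\'ar and Voisin \cite{KV} proved it in general; see \cite{Hu} for algebraic cobordism. Kleiman \cite{Kl} represented $(c-1)!$ times any cycle by means of degeneracy loci, which are smooth if $d\leq c+1$. For larger $d$ the singularities of these loci become arbitrarily complicated. The upper bound in Theorem \ref{growth} is a count of Betti numbers in his construction. The lower bound shows that in codimension two no other construction does better, up to a constant factor.

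The counterexample of \cite{HRT} lies in codimension two on a Grassmannian, and is detected by topological methods. Benoist \cite{Be} gave counterexamples for all $d\geq c$ when $c+1$ has at least three nonzero binary digits. Debarre, and then Benoist and Debarre \cite{BD}, found others on Jacobians, down to ambient dimension six. All of these results concern smooth subvarieties. We have not seen the two questions above stated as conjectures. To our knowledge, however, the first was open even for $c=2$ and points of multiplicity two. Our results do not address rational coefficients on a fixed variety, since $n$ depends on $p$ in Theorem \ref{main}. Benoist and Voisin \cite{BV} relate that problem to Hartshorne's conjecture.

Our method is taken from Grant and Sz\H{u}cs \cite{GS}, who showed that finitely many multi-singularities do not suffice to realize mod $2$ homology classes by smooth maps. Their classifying space is glued from bundles over finitely many spaces $BG$, with $G$ a compact Lie group. Its cohomology therefore grows no faster than a finitely generated algebra, while that of an Eilenberg--Mac Lane space grows faster. They trace this kind of comparison back to Thom and Serre.

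To use it for algebraic cycles we need a universal example with algebraic cohomology, and Grassmannians provide one. A more serious difficulty is that a bound on the multiplicity allows infinitely many singularities, with moduli, and with no evident classifying space. We overcome this by passing to tangent cones. The theorem of Ananyan and Hochster \cite{AH}, which settled Stillman's conjecture, bounds the free resolutions of reduced cones of bounded degree in any number of variables. This gives a bounded number of strata, each controlled by vector bundles of bounded rank.

Section 2 derives a relation among Steenrod operations from the growth comparison. Section 3 shows that no such relation holds on large Grassmannians, and deduces Theorem \ref{main} from Theorem \ref{obstruction}. Families of cones are treated in Section 4, and Theorem \ref{obstruction} is proved in Section 5. Section 6 contains the proof of Theorem \ref{growth}.

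{\em From now on, varieties are irreducible and quasi-projective, and subvarieties and points are closed. In Sections 2 to 5 we fix $c\geq2$ and a prime $p>c$ different from the characteristic of $k$, and we write $\Ch^*$ for Chow groups modulo $p$.}

\section{Steenrod operations and complexes of bounded rank}

For smooth $X$, Brosnan \cite{Br} constructed additive operations
\[
P^i\colon\Ch^j(X)\to\Ch^{j+i(p-1)}(X)
\]
which commute with pull-back. Their sum is a ring homomorphism sending a divisor class $x$ to $x+x^p$. Following Milnor \cite{Mi}, put
\[
D_1=P^1,\qquad D_{r+1}=P^{p^r}D_r-D_rP^{p^r}.
\]
On polynomials in divisor classes $x_i$, the operation $D_r$ acts as the derivation $\delta_r$ with $\delta_rx_i=x_i^{p^r}$. Indeed, $P_t=\sum P^it^i$ satisfies $P_t\delta_r-\delta_rP_t=t^{p^r}\delta_{r+1}P_t$, as one checks on the $x_i$, and it suffices to compare coefficients of $t^{p^r}$.

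For a perfect complex $K$ on $X$, let $s_j(K)$ be the $j$-th power sum of its Chern roots. This class is additive in $K$, and the splitting principle gives
\begin{equation}\label{Ds}
D_r\,s_j(K)=j\,s_{j-1+p^r}(K).
\end{equation}
If $Y\subset X$ is a closed subscheme of pure codimension $c$, then Riemann--Roch without denominators \cite[Example 15.3.1]{Fu} gives
\begin{equation}\label{RR}
s_c(\OO_Y)=c!\,[Y].
\end{equation}
We write $b_x(K)$ for the total dimension of the cohomology of $K\otimes^{\mathbf L}k(x)$. This is an upper semicontinuous function of $x$, and $b_x(\OO_Z)=b_x(Z)$.

\begin{prop}\label{relation}
For every $b\geq1$ there is a nonzero polynomial $R\in\F_p[t_1,\ldots,t_{2b+1}]$, homogeneous of positive degree for the weights $\deg t_r=c-1+p^r$, with the following property. Put
\[
\rho_b(z)=R(D_1z,\ldots,D_{2b+1}z).
\]
If $K$ is a perfect complex on a smooth variety, and $b_x(K)$ is constant and at most $b$, then $\rho_b\big(s_c(K)/c!\big)=0$.
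\end{prop}

\begin{proof}
Consider the graded homomorphism
\begin{gather*}
\F_p[t_1,\ldots,t_{2b+1}]\to\F_p[x_1,\ldots,x_b,y_1,\ldots,y_b],\\
t_r\mapsto\frac{1}{(c-1)!}\sum_{i=1}^b\big(x_i^{c-1+p^r}-y_i^{c-1+p^r}\big).
\end{gather*}
The part of degree at most $j$ has dimension of order $j^{2b+1}$ in the source, and of order $j^{2b}$ in the target. Hence the kernel contains a nonzero homogeneous element $R$, necessarily of positive degree.

Near a given point, represent $K$ by a complex of free modules whose differentials vanish at that point. Since $b_x(K)$ is constant, they vanish at all nearby points, and so they are zero. The cohomology sheaves of $K$ are therefore locally free. After adding trivial bundles we get $s_j(K)=s_j(F)-s_j(F')$ for all $j>0$, with $F$ and $F'$ of rank $b$. Now substitute their Chern roots for the $x_i$ and $y_i$, and use (\ref{Ds}).
\end{proof}

The operation $\rho_b$ commutes with pull-back, and $\rho_b(0)=0$. We shall show that it vanishes on certain strata, and then pass to the whole variety by taking a power. This is the familiar nilpotence argument of Quillen \cite{Qu}, in a form suited to Chow groups.

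By an {\em alteration} of a variety $W$ we mean a projective, surjective, generically finite morphism $W'\to W$ of degree prime to $p$, where $W'$ is a smooth variety. Every variety has one, by a theorem of Gabber \cite[Theorem 2.1]{IT}. In characteristic zero a resolution of singularities will do.

\begin{lemma}\label{nilp}
Let $B$ be a smooth variety and $\alpha\in\Ch^*(B)$. Let $\tau$ be a function from the points of $B$ to a totally ordered set, taking at most $L$ values. Suppose that every subvariety $W\subset B$ has an alteration $\pi\colon W'\to W$ and an open set $U\subset W'$ such that
\begin{enumerate}
\item the pull-back of $\alpha$ to $U$ is zero;
\item $\tau(\pi(w))>\min_W\tau$ for every point $w\in W'\setminus U$.
\end{enumerate}
Then $\alpha^L=0$.
\end{lemma}

\begin{proof}
Number the values of $\tau$ in increasing order. Let $F_i\subset\Ch^*(B)$ be spanned by the subvarieties on which $\tau$ is everywhere at least its $i$-th value. Then $F_1=\Ch^*(B)$ and $F_{L+1}=0$.

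Let $W$ be one of the generators of $F_i$. By (1) and the localization sequence, $\pi^*\alpha$ is represented by a cycle supported on $W'\setminus U$. By (2) and the projection formula,
\[
\deg(\pi)\,\alpha\cdot[W]=\pi_*\pi^*\alpha\in F_{i+1}.
\]
As $\deg(\pi)$ is invertible, $\alpha F_i\subset F_{i+1}$. Hence $\alpha^L=0$.
\end{proof}

\section{Chow rings of Grassmannians}

Let $\Lambda=\Z[c_1,c_2,\ldots]$, with $c_i$ in degree $i$. Evaluation on the dual of the tautological subbundle gives a map $\Lambda\to\CH^*(G_n)$ which sends $c_1$ to $h$ and is an isomorphism in degrees at most $n$. The operations $D_r$ act on $\Lambda/p$ as derivations, compatibly with this map.

By Newton's identities, the power sum $s_j\in\Lambda$ equals $\pm jc_j$ modulo decomposable elements. So $\Lambda/p$ is a polynomial algebra on the $s_j$ with $p\nmid j$ and the $c_j$ with $p\mid j$. The next lemma plays the part which Serre's theorem plays in \cite{GS}.

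\begin{lemma}\label{indep}
If $z\in\Lambda/p$ has degree $c$ and is not a multiple of $c_1^c$, then $D_1z,D_2z,\ldots$ are algebraically independent over $\F_p$.
\end{lemma}

\begin{proof}
Since $c<p$, the element $z$ is a polynomial in $s_1,\ldots,s_c$. Let $j$ be the largest index which occurs. Then $2\leq j<p$, and $\partial z/\partial s_j\neq0$ because all exponents are less than $p$. By (\ref{Ds}),
\[
D_rz=\sum_{i\leq j}i\,\frac{\partial z}{\partial s_i}\,s_{i-1+p^r}.
\]
The index $j-1+p^r$ is prime to $p$, so $s_{j-1+p^r}$ is one of our polynomial generators. It occurs linearly in $D_rz$, with nonzero coefficient $j\,\partial z/\partial s_j$. This coefficient, the other terms of $D_rz$, and the elements $D_1z,\ldots,D_{r-1}z$ involve only generators of smaller degree. Hence $D_rz$ is transcendental over the field generated by its predecessors.
\end{proof}

Granting Theorem \ref{obstruction}, we can now prove the first two results of the introduction.

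\begin{proof}[Proof of Theorem \ref{main}]
Let $Q$ be given by Theorem \ref{obstruction}, and let $n$ be at least the weighted degree of $Q$. Let $Z\subset G_n$ be $m$-bounded of codimension $c$, with class $z\in\Lambda/p$. Then $Q(D_1z,\ldots,D_Mz)$ vanishes in $\Ch^*(G_n)$, and therefore in $\Lambda/p$. By Lemma \ref{indep}, $z$ is a multiple of $c_1^c$. The same then holds for every integral combination of such classes, so $c_c$ is not one of these combinations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
The class $h^c$ is represented by a smooth linear section, so (2) implies (1). If (1) holds, then Theorem \ref{main} shows that $z$ is a multiple of $c_1^c$ modulo every large prime. The coefficients of all other monomials in $z$ are therefore zero. Finally, $h^c$ contains every Schubert class of codimension $c$ with positive coefficient, and there are at least two of these.
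\end{proof}

\section{Families of cones}

A {\em cone} in a vector space is a closed subscheme defined by a homogeneous ideal. Its Hilbert function and Betti table are those of its coordinate ring, viewed as a module over the polynomial ring.

We use the following part of \cite[Theorem D]{AH}. {\em Let $S$ be a polynomial ring over $k$, in any number of variables. Consider a graded $S$-module generated in degree zero, presented by a matrix whose size and whose entries' degrees are at most $d$. Then the length, ranks and twists of its minimal free resolution are bounded in terms of $d$ alone. So are the number and degrees of generators of its associated primes.}

\begin{lemma}\label{stillman}
For fixed $c$ and $m$, only finitely many Betti tables occur among the reduced cones of pure codimension $c$ and degree at most $m$, in vector spaces of arbitrary dimension.
\end{lemma}

\begin{proof}
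Let $I=\mathfrak p_1\cap\cdots\cap\mathfrak p_r$ be the ideal of such a cone, where the $\mathfrak p_i$ are prime and $r\leq m$. A projective variety of degree at most $m$ is cut out set-theoretically by forms of degree $m$ (take joins with general linear spaces). So $\mathfrak p_i$ is a minimal prime of an ideal generated by $c$ general forms of degree $m$ in $\mathfrak p_i$. By the theorem just quoted, $\mathfrak p_i$ has boundedly many generators, of bounded degree. In the exact sequence
\[
0\to S/I\to\bigoplus_iS/\mathfrak p_i\to T\to0,
\]
the middle term and the cokernel $T$ therefore have presentations of bounded size and degree. Applying the theorem again, their Betti tables are bounded. The long exact sequence of $\mathrm{Tor}$ then bounds the Betti table of $S/I$.
\end{proof}

Let $E$ be a vector bundle on a smooth variety $B$. A {\em family of cones} in $E$ is an effective cycle $\CC$ of codimension $c$ on the total space, whose components are invariant under scalars and meet each fibre in codimension at least $c$. All its components dominate $B$. Its {\em class} is
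\[
\gamma(\CC)=0^*[\CC]\in\Ch^c(B),
\]
where $0$ is the zero section. Classes of this kind were studied by Lawson and Michelsohn \cite{LM}.

Let $B'\to B$ be a morphism of smooth varieties. By the condition on the fibres, the refined pull-back of $\CC$ \cite[Chapter 8]{Fu} is a well-defined effective cycle, and it is again a family of cones. This construction is functorial and commutes with $\gamma$. In particular, each point $w\in B$ gives a cycle $\CC_w$ in the fibre $E_w$. By conservation of number \cite[\S10.2]{Fu}, its degree equals that of the generic fibre. We call this the {\em degree} of $\CC$.

\begin{prop}\label{cones}
There are integers $b\geq m$ and $L\geq1$, depending only on $c$ and $m$, such that
\[
\rho_b\big(\gamma(\CC)\big)^L=0
\]
for every family of cones $\CC$ of degree at most $m$, in any vector bundle on any smooth variety.
\end{prop}

\begin{proof}
Given an effective cycle of cones of degree at most $m$, define its {\em $j$-th level} to be the reduced union of the components with coefficient at least $j$. The levels are nested, at most $m$ of them are nonempty, and the cycle is their sum.

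For a point $w\in B$, let $Y_1(w)\supset\cdots\supset Y_m(w)$ be the levels of $\CC_w$. Let $H_j(w)$ be the Hilbert function of $Y_j(w)$, and let $\beta(w)$ be the sum of all the Betti numbers of all the levels. Put
\[
\tau(w)=\big(-H_1(w),\ldots,-H_m(w),\beta(w)\big).
\]
We order Hilbert functions lexicographically, and then order these tuples lexicographically. A Hilbert function is determined by the Betti table and the rank of $E$. Hence Lemma \ref{stillman} gives $b\geq m$ and $L$, depending only on $c$ and $m$, such that $\beta\leq b$ and $\tau$ takes at most $L$ values. We verify the hypotheses of Lemma \ref{nilp} for $\alpha=\rho_b(\gamma(\CC))$.

Let $W\subset B$ be a subvariety, and pull $\CC$ back to an alteration of $W$. The levels of the geometric generic fibre are Galois invariant, so they are defined over a finite purely inseparable extension of the function field. The degree of this extension is prime to $p$. Normalize in it, take the closures of the levels, and make them flat by blowing up the base \cite[Part I, 5.2.2]{RG}. After one more alteration we have an alteration $\pi\colon W'\to W$ and closed subschemes
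\[
\pi^*E\supset\YY_1\supset\cdots\supset\YY_m,
\]
flat over $W'$ and invariant under scalars, whose geometric generic fibres are the levels. Then
\begin{equation}\label{levels}
\pi^*\CC=\sum_j[\YY_j],
\end{equation}
since the two sides have the same generic fibre and all their components dominate $W'$. By flatness, the fibres $\YY_{j,w}$ are empty or of pure codimension $c$, their Hilbert function $H_j$ is independent of $w$, and
\begin{equation}\label{fibres}
\CC_{\pi(w)}=\sum_j[\YY_{j,w}].
\end{equation}

Let $K$ be the derived pull-back of $\bigoplus_j\OO_{\YY_j}$ along the zero section. It is a perfect complex on $W'$. By flatness again, $b_w(K)$ is the sum of all the Betti numbers of the cones $\YY_{j,w}$. Let $\beta_0$ be the least value of this function, and let $U\subset W'$ be the open set on which it is attained. Put
\[
\tau_0=(-H_1,\ldots,-H_m,\beta_0).
\]
For general $w$ the nested cones $\YY_{j,w}$ are reduced, so by (\ref{fibres}) they are the levels of $\CC_{\pi(w)}$. Hence $\tau(\pi(w))=\tau_0$ for general $w$. In particular $\beta_0\leq b$.

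Now let $w\in W'$ be arbitrary, and write $Y_j=Y_j(\pi(w))$. Suppose that $\YY_{i,w}=Y_i$ for all $i<j$. Subtracting these terms from (\ref{fibres}) and comparing supports, we find that $Y_j$ is the reduced scheme underlying $\YY_{j,w}$. So $H_j(\pi(w))\leq H_j$ in every degree, with equality in all degrees only if $\YY_{j,w}=Y_j$.

There are thus two cases. If $\YY_{j,w}\neq Y_j$ for some $j$, then the first such $j$ shows that $\tau(\pi(w))>\tau_0$. Otherwise the Hilbert functions all agree and $\beta(\pi(w))=b_w(K)$. Then $\tau(\pi(w))\geq\tau_0$, with strict inequality if $w\notin U$. Since $\pi$ is surjective, it follows that $\tau_0=\min_W\tau$, and condition (2) of Lemma \ref{nilp} holds.

Finally, (\ref{RR}) and (\ref{levels}) give $\pi^*\gamma(\CC)=s_c(K)/c!$. On $U$ the function $b_w(K)$ is constant and at most $b$. Condition (1) therefore follows from Proposition \ref{relation}.
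\end{proof}

\section{Proof of Theorem \ref{obstruction}}

Let $Z$ be a subvariety of codimension $c$ in a smooth variety $X$. The link with the previous section is that, where the multiplicity is constant, the class of $Z$ is the class of a family of cones.

\begin{prop}\label{equi}
Let $g\colon U\to X$ be a morphism from a smooth variety, such that $e_{g(u)}(Z)$ has the same value $e\geq1$ at all points $u\in U$. Then $g^*[Z]=\gamma(\CC)$ for a family of cones $\CC$ of degree $e$ in $g^*TX$.
\end{prop}

We postpone the proof, and first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{obstruction}]
Take $b$ and $L$ from Proposition \ref{cones}. Let $Z$ be $m$-bounded, and put $\alpha=\rho_b([Z])^L$. Define
\[
\tau(x)=\begin{cases}e_x(Z)&\mbox{if }e_x(Z)\leq m,\\ m+b_x(Z)&\mbox{otherwise.}\end{cases}
\]
In the second case $1\leq b_x(Z)\leq m$, so $\tau$ takes values in $\{0,\ldots,2m\}$.

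Let $W\subset X$ be a subvariety, let $\pi\colon W'\to W$ be any alteration, and put $e=\min_W\tau$. Multiplicities and Betti numbers are upper semicontinuous. Hence the set $U\subset W'$ on which $\tau\circ\pi=e$ is open, and it satisfies condition (2) of Lemma \ref{nilp}. We check condition (1) in three cases.

If $e=0$, then $U$ maps into the complement of $Z$, so $[Z]$ and $\alpha$ pull back to zero. If $1\leq e\leq m$, then $\alpha$ pulls back to zero by Propositions \ref{equi} and \ref{cones}. If $e>m$, then the derived pull-back of $\OO_Z$ to $U$ has constant total Betti number $e-m\leq b$. So $\alpha$ pulls back to zero by (\ref{RR}) and Proposition \ref{relation}.

Lemma \ref{nilp} now gives $\alpha^{2m+1}=0$. We may take $Q=R^{L(2m+1)}$, where $R$ is the polynomial defining $\rho_b$.
\end{proof}

For the remaining proof we need Hironaka's criterion for equimultiplicity, in the algebraic form given in \cite{Li}. {\em Let $(A,\mathfrak m)$ be a formally equidimensional Noetherian local ring, and let $\mathfrak p$ be a prime such that $A/\mathfrak p$ is regular. If $A$ and $A_{\mathfrak p}$ have the same multiplicity, then $\mathrm{gr}_{\mathfrak p}(A)\otimes_AA/\mathfrak m$ has dimension equal to the height of $\mathfrak p$.}

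\begin{proof}[Proof of Proposition \ref{equi}]
The graph $\Gamma\cong U$ of $g$ is a smooth subvariety of $U\times Z$. Its normal bundle in $U\times X$ is $g^*TX$. Let $\CC$ be the fundamental cycle of the normal cone of $\Gamma$ in $U\times Z$. This cycle has pure codimension $c$ in $g^*TX$ and is invariant under scalars. By the definition of pull-back \cite[\S\S6.1, 8.1]{Fu}, we have $g^*[Z]=0^*[\CC]$.

Let $A$ be the local ring of $U\times Z$ at a point $(u,g(u))$, and let $\mathfrak p$ be the ideal of $\Gamma$. As the local ring of a variety, $A$ is formally equidimensional. Since $U$ is smooth, $A$ has multiplicity $e_{g(u)}(Z)=e$. The multiplicity of $A_{\mathfrak p}$ is that of $U\times Z$ at a general point of $\Gamma$, which is also $e$. By the criterion, the fibre of the normal cone over $u$ has dimension $\operatorname{ht}\mathfrak p=\dim Z$.

So $\CC$ is a family of cones. Its generic fibre is the cycle of $\operatorname{Spec}\mathrm{gr}_{\mathfrak p}(A_{\mathfrak p})$, which has degree $e$.
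\end{proof}

\section{Proof of Theorem \ref{growth}}

In this section $k=\C$, and we work with singular cohomology and topological $K$-theory. Fix $c\geq2$, $b\geq1$ and a prime $p>c$. For a virtual bundle $\kappa$, consider the Hankel determinant
\[
\Delta(\kappa)=\det\Big(s_{c+(p-1)(i+j)}(\kappa)\Big)_{0\leq i,j\leq b}.
\]
It is homogeneous of complex degree $(b+1)\big(c+(p-1)b\big)$.

The next result is an instance of the theory of polynomials supported on degeneracy loci \cite{Pr}. We prove it with a classifying space glued from finitely many strata, as in \cite{GS}, using the Euler class argument of Atiyah and Bott \cite{AB}.

\begin{prop}\label{hankel}
Let $\varphi\colon F\to F'$ be a map of complex vector bundles of the same rank on a finite complex. If $\dim\ker\varphi_x\leq b/2$ at every point, then $\Delta(F-F')=0$.
\end{prop}

\begin{proof}
Let $a$ be the rank, and let $G=\GL_a\times\GL_a$ act on $a\times a$ matrices. Write $M_r$ for the open set of matrices of corank at most $r$, and $O_r$ for the orbit of corank exactly $r$. The map $\varphi$ is classified by a map to the Borel construction of $M_r$, where $r=\min(a,\lfloor b/2\rfloor)$. It suffices to show that the universal class $\Delta$ vanishes in $H_G^*(M_r)$. We use induction on $r$, with $M_{-1}=\emptyset$.

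The stabilizer of a point of $O_r$ is homotopy equivalent to $\GL_{a-r}\times\GL_r\times\GL_r$, so $H_G^*(O_r)$ is a polynomial ring. On $O_r$ we have $F-F'=\ker\varphi-\operatorname{coker}\varphi$. In terms of Chern roots, the matrix defining $\Delta$ therefore has entries
\[
\sum_{l=1}^{2r}\pm x_l^c\cdot x_l^{(p-1)i}\cdot x_l^{(p-1)j}.
\]
Its rank is at most $2r\leq b$ and its size is $b+1$. Thus $\Delta$ restricts to zero on $O_r$.

By induction $\Delta$ vanishes on $M_{r-1}=M_r\setminus O_r$, so it is the Gysin image of some $\eta\in H_G^*(O_r)$. Restricting to $O_r$ shows that $\eta$ is annihilated by the Euler class of the normal bundle $\mathrm{Hom}(\ker\varphi,\operatorname{coker}\varphi)$. This Euler class is a nonzero polynomial. Hence $\eta=0$ and $\Delta=0$.
\end{proof}

On the Grassmannian side, integrality in $K$-theory supplies many more independent classes than Lemma \ref{indep} does. Let $V$ be the universal bundle of rank $n$, with Chern roots $x_1,\ldots,x_n$. In degrees at most $n$ we identify symmetric polynomials in the $x_i$ with elements of $\Lambda$, and we recall that $\Lambda\otimes\Q=\Q[s_1,s_2,\ldots]$.

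\begin{lemma}\label{fermat}
Let $\kappa$ be an integral polynomial in the exterior powers of $V$, where $n\geq c$, and put $w_j=s_j(\kappa)$. Suppose that $w_c$ is not a multiple of $c_1^c$ modulo $p$. Then the elements $w_{c+t(p-1)}$, for $t\geq0$ and $c+t(p-1)\leq n$, are algebraically independent over $\Q$.
\end{lemma}

\begin{proof}
We work modulo terms of degree greater than $n$. Introduce variables $y$ and $\varepsilon$ of degree one, and make the substitution
\[
\sigma\colon s_i\mapsto s_i+(y+\varepsilon)^i-y^i.
\]
The Chern characters of the exterior powers of $V$ are the coefficients of the polynomial $\prod_l(1+ue^{x_l})$ in $u$. Its logarithm is a constant plus a linear combination of the $s_i$. Hence $\sigma$ transforms it into
\[
\frac{1+ue^{y+\varepsilon}}{1+ue^{y}}\prod_l(1+ue^{x_l}).
\]
The coefficients of this series in $u$ are integral combinations of exponentials of integral linear forms. The same is then true of $\sigma(\mathrm{ch}\,\kappa)$. So there is a finite expression, with integers $n_\nu,a_\nu,a'_\nu$ and integral linear forms $\mu_\nu$ in the $x_l$, such that
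\[
\sigma(w_j)=\sum_\nu n_\nu(\mu_\nu+a_\nu y+a'_\nu\varepsilon)^j\qquad(1\leq j\leq n).
\]
Comparing coefficients of $\varepsilon y^{i-1}$ gives
\begin{equation}\label{deriv}
\frac{\partial w_j}{\partial s_i}=\binom ji\sum_\nu n_\nu a'_\nu\,a_\nu^{\,i-1}\mu_\nu^{\,j-i}.
\end{equation}

Since $p>c$, the hypothesis gives an index $i$ with $2\leq i\leq c$ such that $\partial w_c/\partial s_i$ is nonzero modulo $p$. So the sum in (\ref{deriv}) is nonzero modulo $p$ for the pair $(i,c)$. Add $t(p-1)$ to both members of the pair. The exponent of $\mu_\nu$ is unchanged, and $a_\nu^{\,i-1}$ is unchanged modulo $p$ by Fermat's theorem, because $i-1\geq1$. The sum therefore remains nonzero.

It follows that $w_{c+t(p-1)}$ involves the variable $s_{i+t(p-1)}$. The earlier members of the sequence have degree at most $c+(t-1)(p-1)$, which is less than $i+t(p-1)$. They do not involve this variable, and the lemma follows.
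\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
For the lower bound, suppose that $b\geq1$ and $b+1\leq\frac12\sqrt{N/c}$. Choose a prime $p$ with $c<p\leq2c$. Then $N>2c$, and the degree of $\Delta$ is at most $2c(b+1)^2\leq N/2$.

Take $n\geq N$, and let $X\subset G_n$ be a general linear section of dimension $N$. By the Lefschetz theorem the pair $(G_n,X)$ is $N$-connected. Let $Y\subset G_n$ be the union of the Schubert cells of real dimension at most $N$. Its inclusion is then homotopic to a map $f\colon Y\to X$. The ring $H^*(Y;\Z)$ is $\Lambda$ truncated above complex degree $N/2$, and $f^*$ identifies $H^{2c}(X;\Z)$ with the degree $c$ part of $\Lambda$. All cells have even dimension, so $K^0(Y)$ is a quotient of $K^0(G_n)$. It is therefore generated as a ring by the exterior powers of $V$, the dual of the tautological subbundle.

Let $Z\subset X$ be a subvariety of codimension $c$ with $b_x(Z)\leq b$ everywhere. Choose a finite locally free resolution $(F_\bullet,d)$ of $\OO_Z$, with Hermitian metrics. The bundles $F_{\mathrm{even}}$ and $F_{\mathrm{odd}}$ have the same rank. The kernel and cokernel of
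\[
d+d^*\colon F_{\mathrm{even}}\to F_{\mathrm{odd}}
\]
at $x$ are the even and odd homology of the fibre of $F_\bullet$, so each has dimension $b_x(Z)/2$. By Proposition \ref{hankel}, the class $\kappa=f^*(F_{\mathrm{even}}-F_{\mathrm{odd}})$ satisfies $\Delta(\kappa)=0$.

In view of its degree, this equation holds in $\Lambda$. It is a nontrivial algebraic relation among the classes $s_{c+t(p-1)}(\kappa)$ with $0\leq t\leq2b$. By Lemma \ref{fermat} and (\ref{RR}), the class $s_c(\kappa)=c!\,f^*[Z]$ is a multiple of $c_1^c$ modulo $p$, and hence so is $f^*[Z]$. The algebraic class $c_c(V)|_X$ is therefore not an integral combination of such classes $[Z]$, even in cohomology. This proves the lower bound.

For the upper bound we follow Kleiman \cite{Kl}. Let $X$ be smooth and projective of dimension $N$. A subvariety $Z$ of codimension two has class $-c_2(\OO_Z)$. By the Whitney formula, $\CH^2(X)$ is thus generated by products of divisors and second Chern classes of vector bundles $E$. Twisting changes $c_2(E)$ by products of divisors, so we may assume that $E$ is globally generated, of rank $r\geq2$. Products of divisors are combinations of smooth complete intersections, which have $b_x\leq4$.

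A general map $\OO_X^{\,r-1}\to E$ is transverse to the stratification by rank. Its degeneracy locus is a disjoint union of normal Cohen--Macaulay subvarieties of codimension two, with total class $c_2(E)$. The locus where the kernel has dimension $j\geq1$ has codimension $j(j+1)$, so it is empty unless $j(j+1)\leq N$. At a point of this locus the Hilbert--Burch resolution has ranks $1$, $j+1$ and $j$. Hence $b_x=2j+2\leq2\sqrt N+2$.
\end{proof}

\begin{rem}
A Cohen--Macaulay singularity of codimension two with $b_x=2j+2$ has its ideal contained in the $j$-th power of the maximal ideal, again by Hilbert--Burch. Its multiplicity is therefore at least $j(j+1)/2$, and equality holds for the degeneracy loci above. So, if one uses Cohen--Macaulay generators in codimension two, the multiplicity required in dimension $N$ has order of growth exactly $N$. For arbitrary subvarieties, Theorem \ref{main} shows that the multiplicity required is unbounded, but our proof gives no useful rate, because it relies on the constants of \cite{AH}.
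\end{rem}

\end{document}
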